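\documentclass[10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Question}[theorem]{The Basic Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sk}{Sk}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
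\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sMbar}{\overline{\mathscr{M}}}
\newcommand{\cMbar}{\overline{\mathcal{M}}}

\title{Compactification of the Moduli of Polarized Calabi--Yau Varieties and Theta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a degeneration of polarized Calabi--Yau varieties of any dimension has a canonical central fiber. It is the KSBA limit of the sum of a balanced basis of theta functions, and for abelian varieties it is Olsson's limit. These central fibers form the universal family over a canonical proper Deligne--Mumford stack with projective coarse moduli space. We prove that this compactification has the extension property of a toroidal compactification: for a smooth family over the complement of a normal crossing divisor, the moduli map becomes regular after a toroidal blow-up of the base. No Torelli theorem and no mirror family are used.
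\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Results and Motivations}
We study the question with which Zhu opens \cite{Zhu}.

\begin{Question}\label{question}
Let a family of polarized Calabi--Yau manifolds $(X,L)$ degenerate over a punctured curve. Does it have a canonical polarized central fiber, and if so, which rule produces it?
\end{Question}

There are many candidates. Every divisor $\Theta\in|L|$ has a limit as a KSBA stable pair, and forgetting $\Theta$ leaves a polarized semi-log-canonical (slc) Calabi--Yau variety. But this variety depends on $\Theta$, already for plane cubics. For abelian varieties, Olsson's compactification \cite{Ols} selects one limit, and Zhu proved that it is the KSBA limit of a sum of theta functions. Both the theta functions and their relative sizes come from the theta group. Following the program of Gross--Hacking--Keel--Siebert for K3 surfaces (see \cite{HLL}), Zhu expected a similar picture for general Calabi--Yau manifolds. It has three parts: a canonical limit, a compactification which carries all these limits in one family, and a toroidal structure at the boundary.

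In this paper we establish a version of all three parts in every dimension. The theta group is replaced by the essential skeleton $\Sk(X)$ of \cite{KS}, a compact set of valuations of the function field of $X$. By a theorem of Blum--Liu \cite{BL}, $H^0(X,L)$ has a basis $\theta_1,\ldots,\theta_N$ which diagonalizes all these valuations at once. We call it a \emph{theta basis}. It is not unique, and rescaling the $\theta_i$ separately changes the limit of their sum. We call a theta basis \emph{balanced} if the number
\[
\sum_{j=1}^N\ \min_{v\in\Sk(X)}v(\theta_i/\theta_j)
\]
is the same for all $i$.

\begin{example}
Let $X=\{x_0\cdots x_{n+1}+tF=0\}\subset\PP^{n+1}$, with $F$ a general form of degree $n+2$, and let $L=\cO(1)$. The skeleton is the boundary of the simplex $\{w_i\geqslant0,\ \sum w_i=1\}$, and $v(x_i/x_j)=w_i-w_j$. The coordinates form a theta basis. All minima with $i\neq j$ equal $-1$, so the basis is balanced. The KSBA limit of $\sum x_i=0$ lives on the union of the coordinate hyperplanes. For $n=1$ this is the triangle $I_3$, while the divisor $x_0=0$ leads to the nodal curve $I_1$.
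\end{example}

Our Calabi--Yau varieties have trivial canonical bundle and may have canonical singularities. The only condition on the ample line bundle $L$ is $H^0(X,L)\neq0$.

\begin{theorem}[Theorem~\ref{canonical model} and Proposition~\ref{abelian}]\label{first}
Let $(X,L)$ be a polarized Calabi--Yau variety over a punctured algebraic curve. After a finite base change it has a balanced basis, and the polarized model underlying the KSBA extension of $(X,\{\sum\theta_i=0\})$ does not depend on the balanced basis. For abelian varieties it is Olsson's model.
\end{theorem}

We call it the \emph{canonical model}. Given \cite{BL}, Theorem~\ref{first} is not hard. However, the canonical model is defined one curve at a time, and there is no evident reason why the limits along different curves should fit together. Our main results are the next two theorems. Let $\sM$ be the normalization of an irreducible component of the moduli stack of polarized Calabi--Yau varieties.

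\begin{theorem}[Theorem~\ref{compactification}]\label{second}
The stack $\sM$ is a dense open substack of a canonical normal proper Deligne--Mumford stack $\sMbar$ with projective coarse moduli space $\cMbar$. The universal family extends to a family of polarized slc Calabi--Yau varieties over $\sMbar$, whose pull-back to any curve with generic point in $\sM$ is the canonical model. \'Etale locally on $\sMbar$ there is a basis which is balanced along all such curves.
\end{theorem}

The stack $\sMbar$ involves no choices, and is characterized by a universal property. In general $\sM$ is not an arithmetic quotient, so we cannot ask whether $\cMbar$ is a toroidal compactification in the classical sense. We can ask whether it has the extension property that toroidal compactifications have.

\begin{theorem}[Theorem~\ref{toroidal}]\label{third}
Let $\Delta$ be a simple normal crossing divisor in a smooth variety $S$, and let $S\setminus\Delta\to\sM$ be a family of Calabi--Yau manifolds. Then the normalized graph $S'$ of $S\dashrightarrow\cMbar$ is a toroidal modification of $(S,\Delta)$. \'Etale locally on $S'$, and after a Kummer cover, the family extends to the family of canonical models.
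\end{theorem}

Thus every such family determines a canonical subdivision of the cone complex of $(S,\Delta)$. In particular, it has slc Calabi--Yau reduction after a purely combinatorial change of the base, whereas weak semistable reduction requires an alteration. We also show that, in the coordinates given by a theta basis, the map from the total space of the linear systems $|L|$ to the KSBA moduli space is resolved by a toroidal modification. For K3 surfaces, $\cMbar$ is a semitoroidal compactification in every degree (Corollary~\ref{K3}).

Let us compare these results with earlier work. Koll\'ar--Xu \cite{KX} and Birkar \cite{Bir22} compactify the moduli of Calabi--Yau varieties with a chosen divisor. Odaka \cite{Oda} posed the problem of compactifying without a divisor, and extended the universal family after an alteration. Birkar \cite{Bir26} obtains compactifications from canonical jet divisors, on the loci where a jet evaluation map is generically an isomorphism. The Baily--Borel compactification of \cite{BFMT} is canonical and has a Borel extension property, but does not come with a family. The closest precedents for Theorem~\ref{third} are the theorems of Alexeev \cite{Ale} and Olsson for abelian varieties, and the theorem of Alexeev--Engel \cite{AE} on recognizable divisors on K3 surfaces. They rest on uniformization, or on the Torelli theorem and the deformation theory of Kulikov models.

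Several ideas below are borrowed. The balancing rule imitates Zhu's average over the cusp models of the mirror family \cite[\S2.3]{Zhu}. Theta bases are the valuatively independent bases of \cite{Li,BL}. Degenerating a whole linear system inside a moduli space is the idea of the Chow quotient \cite{KSZ}. Testing a limit on one-parameter families of degenerations is the point of view of \cite{AE}. Reading the singularities of a central fiber from the growth of the Hodge norm goes back to Wang \cite{Wan}, and lifting sections by running the minimal model program in a family is a standard method (see \cite{dFH}). The new ingredients are an intrinsic description of theta functions inside the KSBA moduli space (Proposition~\ref{frames}), and the equisingularity of minimal models along a smooth boundary divisor (Proposition~\ref{equisingular}).

We do not identify our subdivisions with the Mori fans of mirror families. We also do not claim that $\sMbar$ is the smallest compactification carrying the canonical models, or that its singularities are toroidal in general.

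\subsection{Outline of the Paper}
In Sect.~\ref{2} we work over a curve. We define the canonical model in Sect.~\ref{2.2}. In Sects.~\ref{2.3} and~\ref{2.4} we show how theta bases can be read off from the limit of $|L|$ in the KSBA moduli space. In Sect.~\ref{3} we use this to construct theta bases over higher dimensional bases, and then glue the stack $\sMbar$. Sect.~\ref{4} proves Theorem~\ref{third}. Most of the work there is done over a surface with a smooth boundary curve. Sect.~\ref{5} treats abelian varieties and K3 surfaces.

\subsection{Conventions and Notations}\label{conventions}
We work over $\C$, and follow \cite{KM,Kol13} for singularities of pairs.

A \emph{polarized Calabi--Yau variety} is a normal projective variety $X$ of dimension $n$, with canonical singularities and $\omega_X\cong\cO_X$, together with an ample line bundle $L$ such that $N:=h^0(X,L)>0$. In a family, the polarization is a section of the relative Picard sheaf. Since $L$ has no higher cohomology, the linear systems form a $\PP^{N-1}$-bundle $|L|$. The moduli stack is separated and Deligne--Mumford, its components are of finite type, and it is smooth at the points where $X$ is smooth.

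A \emph{stable pair} $(Y,\Theta)$ is a connected projective slc variety with $K_Y\sim_\Q0$, and an effective ample $\Q$-Cartier Weil divisor $\Theta$ which contains no lc center of $Y$. We count the irreducible components among the lc centers. Equivalently, $(Y,\epsilon\Theta)$ is KSBA stable for small $\epsilon>0$. Recall that an intersection of lc centers is a union of lc centers. A \emph{stable family} over a normal base is a flat projective family of stable pairs in which $\Theta$ and the relative canonical divisor are $\Q$-Cartier. For fixed $n$ and $\Theta^n$, stable families are classified by a proper Deligne--Mumford stack $\sP$ with projective coarse moduli space $\cP$ (\cite{KX}, \cite[Theorem 1.14]{Bir22}, \cite{Kol23}). We fix an embedding $\cP\subset\PP^r$.

A \emph{base} is a normal variety $Q$ with a dense open subset $Q^\circ$. An \emph{arc} is a morphism $\spec R\to Q$, where $R$ is the local ring of a closed point of a smooth curve, sending the generic point into $Q^\circ$. We will often use two valuative criteria. A regular function on $Q^\circ$ is regular at $p\in Q$ if it is regular on every arc centered at $p$. Two fractional ideals have the same normalized blow-up near $p$ if they have the same order on every arc centered at $p$.

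Finally, $\T=\mathbb{G}_m^N$, and $\PP(V)$ is the space of lines in $V$.

\section{The Canonical Central Fiber}\label{2}
\subsection{Stable Models: The Setup}\label{2.1}
Let $R$ be the local ring of a closed point of a smooth curve, $K$ its field of fractions and $t$ a uniformizer. Let $(X,L)$ be a polarized Calabi--Yau variety over $K$, and $V=H^0(X,L)$. We make finite base changes when needed, without changing the notation. The valuation $\ord$ stays normalized by $\ord t=1$, and for $c\in\Q$ we write $t^c$ for an element of order $c$.

For $0\neq s\in V$, the pair $(X,\dv s)$ extends after a base change to a unique stable family $(\cX,\Theta)$ over $R$, the \emph{stable model of $s$}. The scheme $\cX$ is normal, the pair $(\cX,\cX_0)$ is log canonical, and its lc centers are those of $\cX_0$. The pairs $(\cX,\cX_0)$ for different $s$ are crepant birational. Their quasi-monomial lc places $v$, normalized by $v(t)=1$, form the \emph{essential skeleton} $\Sk=\Sk(X)$; see \cite{NX} and \cite[\S2]{BL}. It is a finite union of simplices, on which $v\mapsto v(g)$ is continuous for every nonzero rational function $g$. Under a base change the new skeleton surjects onto the old one.

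For $s\in V$ we put $v(s):=v(s/s_*)$, where $s_*$ is a fixed nonzero section whose choice will not matter. We write $s\sim s'$ if $v(s)=v(s')$ for all $v\in\Sk$, and we put
\[
\Lambda(s):=\{g\in V;\ v(g)\geqslant v(s)\ \text{for all } v\in\Sk\}.
\]

\begin{lemma}\label{sections}
Let $(\cX,\Theta)$ be the stable model of $s$. Then
\[
H^0(\cX,m\Theta)=\{g\in H^0(X,mL);\ v(g/s^m)\geqslant0\ \text{for all } v\in\Sk\},
\]
and it suffices to test the inequality on the components of $\cX_0$. For $0\neq g\in\Lambda(s)$, the pair $(\cX,\Theta+\dv(g/s))$ is a stable family if and only if $g\sim s$.
\end{lemma}

\begin{proof}
Since $\Theta$ contains no lc center, $v(\Theta)=0$ for $v\in\Sk$. So the $\Q$-Cartier divisor $m\Theta+\dv(g/s^m)$ has value $v(g/s^m)$ at $v$. If it is effective, all these values are nonnegative. Conversely, it is effective on $X$, and the components of $\cX_0$ belong to $\Sk$. Finally, an effective $\Q$-Cartier divisor contains no lc center exactly when all its values on $\Sk$ vanish.
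\end{proof}

In particular, the polarized model $(\cX,\cO(\Theta))$ depends only on the function $v\mapsto v(s)$, up to an additive constant.

\subsection{Balanced Bases}\label{2.2}
\begin{definition}
A basis $\theta=(\theta_1,\ldots,\theta_N)$ of $V$ is a \emph{theta basis} if
\begin{equation}\label{independence}
v\Big(\sum_i a_i\theta_i\Big)=\min_i\big(\ord a_i+v(\theta_i)\big)
\end{equation}
for all $a_i\in K$ and $v\in\Sk$, and the same holds after every finite base change.
\end{definition}

Suppose that $\theta$ is a theta basis and $\theta_i'=\sum_ja_{ij}\theta_j$ is any basis. There is a permutation $\sigma$ with $\sum_i\ord a_{i\sigma(i)}\leqslant\ord\det(a_{ij})$. Adding the inequalities $v(\theta'_i)\leqslant\ord a_{i\sigma(i)}+v(\theta_{\sigma(i)})$ gives
\begin{equation}\label{Hadamard}
\sum_iv(\theta_i')\leqslant\ord\det(a_{ij})+\sum_iv(\theta_i).
\end{equation}
If equality holds, then by Cramer's rule the inverse matrix $(b_{ji})$ satisfies $\ord b_{ji}\geqslant v(\theta_j)-v(\theta'_i)$. It follows that $\theta'$ also satisfies \eqref{independence} at $v$.

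The next proposition is due to Blum--Liu, apart from the remark on base change.

\begin{proposition}\label{existence}
After a finite base change, $V$ has a theta basis. If $\theta$ and $\theta'$ are theta bases, then after reordering $\theta_i'\sim t^{c_i}\theta_i$ for some $c_i\in\Q$.
\end{proposition}

\begin{proof}
We may assume that a resolution of $X$ has a semistable model over $R$. As $X$ is defined over the function field of a curve, there is a basis satisfying \eqref{independence} over $K$ (\cite{BL}, Theorem 1.3 and the paragraph following it). We check that it survives base change. Condition \eqref{independence} is insensitive to completion, so it suffices to adjoin $t^{1/m}$. By semistability this does not change $\Sk$. If the barycentric coordinates of $v$ in its simplex are linearly independent over $\Q$, then the value group of $v$ meets $\Q$ in $\Z$. The terms of a sum $\sum_{k=0}^{m-1}t^{k/m}s_k$ with $s_k\in V$ then have distinct values, and \eqref{independence} follows. Such $v$ are dense in $\Sk$.

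For the second statement, apply \eqref{Hadamard} in both directions. It must be an equality for every $v$. Hence so is each of the inequalities that were added to obtain it.
\end{proof}

For a theta basis $\theta$ put
\[
\mu_{ij}:=\min_{v\in\Sk}v(\theta_i/\theta_j).
\]
By Lemma~\ref{sections}, the minimum is attained at a component of the stable model of $\theta_j$, so it is rational. After a base change, \eqref{independence} gives
\begin{equation}\label{cusp lattice}
\Lambda(\theta_j)=\bigoplus_iR\,t^{-\mu_{ij}}\theta_i.
\end{equation}

\begin{definition}
A theta basis is \emph{balanced} if $\sum_j\mu_{ij}$ does not depend on $i$.
\end{definition}

Replacing each $\theta_i$ by $t^{c_i}\theta_i$ adds $c_i-c_j$ to $\mu_{ij}$. So the new basis is balanced exactly when
\begin{equation}\label{average}
c_i=-\frac1N\sum_j\mu_{ij}+\text{constant}.
\end{equation}
This is the average of the $N$ rescalings that occur in \eqref{cusp lattice}.

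\begin{theorem}\label{canonical model}
After a finite base change, $V$ has a balanced basis $\theta$. Up to a common scalar, the lattice $\bigoplus_iR\theta_i$ and the $\sim$-class of $\sum_i\theta_i$ do not depend on $\theta$. Hence the polarized model underlying the stable model of $\sum_i\theta_i$ does not depend on $\theta$.
\end{theorem}

\begin{proof}
Existence follows from \eqref{average}. Let $\theta$ and $\theta'=a\theta$ be balanced. By Proposition~\ref{existence} and \eqref{average}, after reordering and multiplying by a common scalar we have $\theta'_i\sim\theta_i$. Then $\sum\theta_i'\sim\sum\theta_i$ by \eqref{independence}. Summing $\mu_{jk}\geqslant\mu_{ji}+\mu_{ik}$ over $k$ and using that $\theta$ is balanced, we get $\mu_{ji}\leqslant0$. Therefore
\[
\ord a_{ij}\geqslant\max_{v\in\Sk}v(\theta_i/\theta_j)=-\mu_{ji}\geqslant0.
\]
By symmetry $a\in\mathrm{GL}_N(R)$. The last statement follows from Lemma~\ref{sections}.
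\end{proof}

This polarized model is the \emph{canonical model}. By construction it is compatible with isomorphisms and with finite base change.

\subsection{The Limit of the Linear System}\label{2.3}
Every member of $|L|=\PP(V)$ gives a stable pair over $K$. The resulting morphism $\PP(V)\to\cP_K$ is finite, because $\Aut(X,L)$ is finite. Let $\cB_R$ be the normalization of $\cP\times\spec R$ in $\PP(V)$. It is a projective model of $\PP(V)$. If its special fiber is reduced, then it commutes with finite base change.

The morphism $\PP(V)\to\PP^r_K$ is given by a tuple $\Phi$ of forms of some degree $\ell$ with no common zero. For a basis $\theta$ write
\[
\Phi\Big(\sum_iz_i\theta_i\Big)=\sum_{|I|=\ell}\Phi_Iz^I,\qquad\Phi_I\in K^{r+1}.
\]
The order of a tuple is the minimum of the orders of its entries. Let $\Pi$ be the convex hull of $\{(I,k);\ k\geqslant\ord\Phi_I\}$. Let $\cB_\Pi$ be the associated polarized toric scheme over $R$: the sections of $\cO(m)$ are spanned by the monomials $t^kz^I$ with $(I,k)\in m\Pi$.

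\begin{proposition}\label{torus}
A basis $\theta$ is a theta basis if and only if the diagonal action of $\T$ on $\PP(V)$ extends to $\cB_R$. In this case $\cB_R=\cB_\Pi$, and over every finite extension of $K$
\begin{equation}\label{order of Phi}
\ord\Phi\Big(\sum_ia_i\theta_i\Big)=\min_I\big(\ord\Phi_I+\langle I,\ord a\rangle\big)\qquad\text{for all } a_1,\ldots,a_N\neq0.
\end{equation}
\end{proposition}

\begin{proof}
Fix nonzero $a_i$, and put $s_z=\sum z_ia_i\theta_i$ for $z\in\T$.

Suppose that $\theta$ is a theta basis. Then all the $s_z$ are equivalent, so by Lemma~\ref{sections} they form a stable family over $\spec R\times\T$. Hence the moduli map to $\cP$ is regular, and the entries of $\Phi(s_z)$ generate an invertible fractional ideal of $R[z^{\pm1}]$. This ideal is trivial on the generic fiber, so it is generated by a power of $t$. Computing the exponent at $z=1$ and at the generic point of $\T$ gives \eqref{order of Phi}. Thus the entries of $\Phi$ are sections of $\cO(1)$ on $\cB_\Pi$ with no common zero. They define a finite morphism $\cB_\Pi\to\cP\times\spec R$. Since $\cB_\Pi$ is normal, it is $\cB_R$.

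Conversely, suppose that $\T$ acts on $\cB_R$. Then the moduli map of the divisors $\dv s_z$ is an orbit map, so it is regular on $Q=\spec R\times\T$. For a given $v$, the equality $v(s_z)=\min_iv(a_i\theta_i)$ fails only on a proper linear subspace of $\C^N$. By continuity in $v$, it holds on all of $\Sk$ for a very general point $z'$. Let $\cX$ be the stable model of $s_{z'}$. All the $s_z$ lie in $\Lambda(s_{z'})$, so they define a relatively ample $\Q$-Cartier divisor $\Theta$ on $\cX\times\T$. This is a stable family outside a subset of codimension two in $Q$.

On a finite normal cover $Q'\to Q$ the moduli map lifts to $\sP$. The resulting stable family agrees with the pull-back of $(\cX\times\T,\Theta)$ outside codimension two in $Q'$. Both total spaces are normal and flat over $Q'$, and both divisors are relatively ample. So they are the $\proj$ of the same ring. Hence $(\cX\times\T,\Theta)$ is stable everywhere, and $s_1\sim s_{z'}$ by Lemma~\ref{sections}. This proves \eqref{independence} for nonzero $a_i$. The general case follows by letting some $\ord a_i$ tend to infinity.
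\end{proof}

\subsection{Pure Sections}\label{2.4}
We now locate the theta functions on the special fiber of $\cB_R$, in a way which does not refer to $R$. Call a stable pair $(Y,\Theta)$, or the corresponding point of $\cP$, \emph{pure} if $Y$ has exactly one minimal lc center. Fix a theta basis $\theta$.

\begin{lemma}\label{pure}
The stable model of $s$ has pure special fiber if and only if $s\sim t^c\theta_j$ for some $j$ and $c$.
\end{lemma}

\begin{proof}
Let $(\cX,\Theta)$ be the stable model. For $g\in\Lambda(s)$, the function $g/s$ is regular at the generic point of every lc center.

Suppose that $Z$ is the only minimal lc center. Write $s=\sum a_j\theta_j$. By \eqref{independence} each term lies in $\Lambda(s)$, and some $a_j\theta_j/s$ does not vanish on $Z$. Every lc center contains $Z$, so $a_j\theta_j\sim s$ by Lemma~\ref{sections}.

Conversely, let $s=\theta_j$, and suppose that $Z\neq Z'$ are minimal lc centers. They are disjoint. Take a log resolution $\pi:W\to\cX$ of $\cX_0+\Theta$, and write $K_W+B=\pi^*(K_\cX+\cX_0)$. Let $E$ be the sum of the components of $B^{=1}$ that map into $Z\cup Z'$. We may assume that $\pi(E)=Z\cup Z'$. No component of $B^{=1}$ occurs in $\pi^*\Theta$. Put $A=\lceil\pi^*\Theta-B^{<1}\rceil$. Then $\pi_*\cO(A)=\cO(\Theta)$, and
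\[
A-E\ \sim_\Q\ K_W+(B^{=1}-E)+(A-\pi^*\Theta+B^{<1})+\pi^*\Theta.
\]
The two brackets add up to a simple normal crossing boundary, and $\Theta$ is ample. So the Ambro--Fujino vanishing theorem \cite[Theorem 6.3]{Fuj} gives $H^1(\cX,\pi_*\cO(A-E))=0$. The quotient $\cO(\Theta)/\pi_*\cO(A-E)$ is the direct sum of a sheaf on $Z$ and a sheaf on $Z'$. Hence $s=g+g'$ with $g,g'\in\Lambda(s)$, where $g/s$ vanishes on $Z$ and $g'/s$ vanishes on $Z'$.

The coefficients of $\theta_j$ in $g$ and $g'$ lie in $R$ and add up to $1$, so one of them is a unit. By \eqref{independence}, $g\sim s$ or $g'\sim s$. This contradicts Lemma~\ref{sections}.
\end{proof}

\begin{lemma}\label{finite automorphisms}
If $(Y,\Theta)$ is pure and $A=\cO(m\Theta)$ is very ample, then $\Aut(Y,A)$ is finite.
\end{lemma}

\begin{proof}
The group is linear algebraic, so it suffices to exclude $\mathbb{G}_a$ and $\mathbb{G}_m$. Since $Y$ is slc and $K_Y\sim_\Q0$, each component of the smooth locus of $Y$ has nonnegative logarithmic Kodaira dimension. It is therefore not covered by affine lines, which excludes $\mathbb{G}_a$. If $\mathbb{G}_m$ acts faithfully, some eigenvector in $H^0(Y,A)$ does not vanish on the minimal lc center. Its divisor gives a stable pair with infinitely many automorphisms, which is impossible.
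\end{proof}

Say that two indices $i,j$ are in the same \emph{class} if $v(\theta_i/\theta_j)$ is constant on $\Sk$. We rescale so that $\theta_i\sim\theta_j$ in this case. Assume that the special fiber $B$ of $\cB_R$ is reduced. A point of $B$ is \emph{pure} if its image in $\cP$ is pure.

\begin{lemma}\label{pure locus}
The pure points form an open subset of $B$, with one connected component $U_\alpha$ for each class $\alpha$. Let $j\in\alpha$. After a base change, $\cB_R$ coincides along $U_\alpha$ with $\PP(\Lambda(\theta_j))$, and in the coordinates $b_i$ given by \eqref{cusp lattice},
\[
U_\alpha=\PP^{N-1}\setminus\{b_i=0\ \text{for all } i\in\alpha\}.
\]
A point $[s]\in\PP(V)$ specializes into $U_\alpha$ if and only if $s\sim t^c\theta_j$ for some $c$.
\end{lemma}

\begin{proof}
Define $U_\alpha$ by the formula, and let $\mathcal U_\alpha\subset\PP(\Lambda(\theta_j))$ be the union of $U_\alpha$ and the generic fiber. Let $\cX$ be the stable model of $\theta_j$, and $Z$ its minimal lc center. Let $g=\sum b_it^{-\mu_{ij}}\theta_i$ with $b_i\in R$. If $b_i$ is a unit for some $i\in\alpha$, then $g\sim\theta_j$ by \eqref{independence}. Otherwise no term of $g$ is equivalent to $\theta_j$. Then every term vanishes on $Z$, and $g\not\sim\theta_j$.

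So the tautological divisor on $\cX\times_R\mathcal U_\alpha$ is a stable family, and gives a morphism $\mathcal U_\alpha\to\cP\times\spec R$. On $U_\alpha$ the map $g\mapsto g^m\in|m\Theta|_{\cX_0}|$ is quasi-finite, and points with the same image in $\cP$ go to one orbit of the group in Lemma~\ref{finite automorphisms}. So our morphism is quasi-finite. By Zariski's main theorem, $\mathcal U_\alpha$ is an open subscheme of $\cB_R$. The last assertion follows from this and the first paragraph.

Every closed point of $B$ is the specialization of some $[s]$ after a base change. Hence the $U_\alpha$ are disjoint, and by Lemma~\ref{pure} their union is the set of pure points.
\end{proof}

The coordinates $b_i$ with $i\in\alpha$ give a projection $U_\alpha\to\PP^{|\alpha|-1}$. Up to a projective transformation, it is determined by the abstract variety $U_\alpha$. Indeed, $|\alpha|$ is the Euler characteristic of $U_\alpha$, and if $|\alpha|\geqslant2$, the ample generator of $\mathrm{Pic}\,U_\alpha$ recovers the embedding in $\PP^{N-1}$. So the following notion depends only on the morphism $B\to\cP$.

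\begin{definition}
A \emph{frame} of $B$ is a set of $N$ pure points, of which $|\alpha|$ lie in $U_\alpha$ and have linearly independent images in $\PP^{|\alpha|-1}$, for every $\alpha$.
\end{definition}

\begin{proposition}\label{frames}
Frames exist. Any $N$ sections which specialize to a frame form a theta basis.
\end{proposition}

\begin{proof}
The points $[\theta_i]$ specialize to a frame. Suppose that the sections $\theta'_i=\sum_ja_{ij}\theta_j$ specialize to a frame. By Lemma~\ref{pure locus} we can reorder and rescale them so that $\theta'_i\sim\theta_i$. Then each block $(a_{ij})_{i,j\in\alpha}$ is invertible over $R$. If a permutation $\sigma$ does not preserve every class, one of the functions $v(\theta_i/\theta_{\sigma(i)})$ is not constant, while their sum is zero. Hence
\[
\sum_i\ord a_{i\sigma(i)}\geqslant\sum_i\max_{v\in\Sk}v(\theta_i/\theta_{\sigma(i)})>0.
\]
So $\det(a_{ij})$ is a unit, and equality holds in \eqref{Hadamard} for all $v$.
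\end{proof}

\section{Extending the Universal Family}\label{3}
\subsection{Local Charts}\label{3.1}
A \emph{branchvariety} over $\cP$ is a reduced projective scheme with a finite morphism to $\cP$. By Alexeev--Knutson \cite{AK}, flat families of equidimensional branchvarieties with a given Hilbert polynomial form a proper Deligne--Mumford stack $\mathscr{B}r$. Its coarse moduli space is projective by \cite{HHJR}.

Sending $(X,L)$ to the branchvariety $|L|\to\cP$ defines a morphism $\sM\to\mathscr Br$. It is quasi-finite, since any one point of the image of $|L|$ determines $(X,L)$. Let $\sN$ be the normalization of $\mathscr Br$ in $\sM$. It is normal and finite over $\mathscr Br$. By Zariski's main theorem, it has a dense open substack $\sN^\circ$ which is the relative coarse moduli space of $\sM\to\mathscr Br$. The universal branchvariety $\cB\to\sN$ is a $\PP^{N-1}$-bundle over $\sN^\circ$, whose pull-back to $\sM$ is $|L|$.

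The generic point of an arc in $\sN$ lifts to $\sM$ after a base change. The pull-back of $\cB$ to the arc is flat with reduced special fiber, hence normal. So it is the scheme $\cB_R$ of Sect.~\ref{2.3}.

Let $Q$ be a base with a morphism $Q^\circ\to\sN^\circ$. A \emph{basis} will mean a trivialization $\cB|_{Q^\circ}\cong\PP^{N-1}\times Q^\circ$, that is, a basis up to a common factor. It is a \emph{theta basis on $Q$}, or a \emph{balanced basis on $Q$}, if it is one along every arc in $Q$.

\begin{proposition}\label{local theta}
Every point of $\sN$ has an \'etale neighborhood $T$ with a theta basis on $T$, and units $g_{ij}\in\cO(T^\circ)^*$, such that $\mu_{ij}=\ord g_{ij}$ along every arc in $T$.
\end{proposition}

\begin{proof}
Let $p$ be a closed point of an \'etale chart $T$, and choose a frame of the fiber $\cB_p$. By Lemma~\ref{pure locus}, the flat morphism $\cB\to T$ is smooth at these $N$ points. After passing to an \'etale neighborhood of $p$, there are sections $\beta_1,\ldots,\beta_N$ of its smooth locus through them.

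Every arc centered at $p$ has the same special fiber $\cB_p\to\cP$, and being a frame depends only on this fiber. So by Proposition~\ref{frames} the $\beta_i$ give a theta basis along every arc centered at $p$. In particular, $p$ is not in the closure of the locus in $T^\circ$ where they are linearly dependent. Shrinking $T$, we get a diagonal action of $\T$ on $\cB|_{T^\circ}$.

For large $m$, the direct image $\mathcal E$ of $\cO_\cB(m)$ is a vector bundle on $T$, which commutes with base change and embeds $\cB$ in a projective bundle. Over $T^\circ$ it decomposes into weight spaces for $\T$. By Proposition~\ref{torus}, the projectors onto the weight spaces are regular on every arc centered at $p$. So they are regular near $p$. After shrinking $T$ again, $\T$ acts on $\mathcal E$, and hence on $\cB$, which is the closure of $\cB|_{T^\circ}$. Now the other direction of Proposition~\ref{torus} shows that the $\beta_i$ give a theta basis along \emph{every} arc in $T$.

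The section $\beta_j$ is fixed by $\T$. So the pull-back $\beta_j^*T_{\cB/T}$ of the relative tangent bundle splits into line bundles $\mathcal T_{ij}$, $i\neq j$. Over $T^\circ$, the bundle $\mathcal T_{ij}$ is the space of homomorphisms from the line $\beta_j$ to the line $\beta_i$. Shrink $T$ so that all $\mathcal T_{ij}$ are trivial. Generators of the $\mathcal T_{i1}$ determine a basis $\theta$. A generator of $\mathcal T_{ij}$ has the form $\theta_j\mapsto g_{ij}^{-1}\theta_i$, with $g_{ij}\in\cO(T^\circ)^*$. Along an arc, $\cB$ agrees near $\beta_j$ with $\PP(\Lambda(\theta_j))$ by Lemma~\ref{pure locus}. So \eqref{cusp lattice} gives $\ord g_{ij}=\mu_{ij}$. We put $g_{ii}=1$.
\end{proof}

\begin{lemma}\label{change of basis}
Two balanced bases $\theta,\theta'$ on $Q$ differ by a morphism $Q\to\mathrm{PGL}_N$. Suppose that $Q^\circ\to\sN^\circ$ comes from a family $X\to Q^\circ$ in $\sM$, and that $(X,\dv\sum\theta_i)$ extends to a stable family $(\cX,\Theta)$ over $Q$. Then $\dv\sum\theta_i'$ extends to a stable family $(\cX,\Theta')$ on the same $\cX$, and $\Theta'$ is linearly equivalent to $\Theta$ locally on $Q$.
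\end{lemma}

\begin{proof}
By Theorem~\ref{canonical model}, the transition map $Q^\circ\to\mathrm{PGL}_N$ extends over every arc. Since $\mathrm{PGL}_N$ is affine, it extends over $Q$. Locally we lift it to $\mathrm{GL}_N(\cO_Q)$.

Put $s=\sum\theta_i$ and $s'=\sum\theta'_i$. The functions $\theta_i/s$ are sections of $\cO(\Theta)$. Indeed, a vertical prime divisor of $\cX$ dominates a prime divisor of $Q$, and we can test regularity on a general arc through the latter, using Lemma~\ref{sections}. So $\Theta':=\Theta+\dv(s'/s)$ is effective. It is stable along every arc, because $s'\sim s$ there. Hence all its fibers are stable.
\end{proof}

\subsection{Construction of the Stack}\label{3.2}
We glue by the following remark. A morphism from a normal variety to a separated Deligne--Mumford stack is determined, up to a unique isomorphism, by its restriction to a dense open subset, because the diagonal is finite. Suppose that two normal separated Deligne--Mumford stacks contain the same dense open substack $\mathscr U$. Suppose also that for every base $Q$, a morphism $Q^\circ\to\mathscr U$ extends over $Q$ to one of them exactly when it extends to the other. Applying this to \'etale charts, we see that the two stacks are canonically isomorphic. Therefore stacks which are constructed \'etale locally, and which are characterized by the same extension property, glue.

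\begin{theorem}\label{compactification}
There is a unique normal proper Deligne--Mumford stack $\sMbar$, containing $\sM$ as a dense open substack, with the following property. For a base $Q$, a family $Q^\circ\to\sM$ extends to a morphism $Q\to\sMbar$ if and only if
\begin{itemize}
\item[a)] the linear systems $|L|\to\cP$ extend to a family of branchvarieties over $Q$, and
\item[b)] \'etale locally there is a balanced basis $\theta$ on $Q$, and $(X,\dv\sum\theta_i)$ extends to a stable family over $Q$.
\end{itemize}
The polarized families underlying b) glue to a family over $\sMbar$, which is the canonical model along every arc. The coarse moduli space $\cMbar$ is projective.
\end{theorem}

\begin{proof}
\emph{Step 1: balancing.} Take a chart $T$ as in Proposition~\ref{local theta}, and put $h_i=\prod_jg_{ij}$. Let $T_1^\circ\to T^\circ$ be the torsor of $N$-th roots of the units $h_i/h_1$, under the finite group $G=(\boldsymbol\mu_N)^{N-1}$. Let $T_1$ be the normalization of $T$ in $T_1^\circ$. By \eqref{average}, the sections $(h_i/h_1)^{-1/N}\theta_i$ form a balanced basis on $T_1$.

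We claim that a morphism of bases $Q\to T$ lifts to $[T_1/G]$ if and only if there is a balanced basis \'etale locally on $Q$. We have just seen one direction. Conversely, let $\theta'$ be a balanced basis on $Q$. Along each arc, it spans the same lattice as a balanced rescaling of $\theta$, by Theorem~\ref{canonical model}. So the projectors onto the lines spanned by the $\theta_i$, written in the basis $\theta'$, are regular on all arcs, and hence on $Q$. They split $\bigoplus\cO_Q\theta'_i$ into line bundles. Local generators $\lambda_i\theta_i$ of these line bundles form a balanced basis. Therefore $\lambda_i^Nh_i/\lambda_1^Nh_1$ has order zero on every arc, and is a unit on $Q$. So the torsor is trivial \'etale locally on $Q$, which proves the claim.

By the claim, the stacks $[T_1/G]$ glue to a normal proper stack $\sN_1\to\sN$, which is an isomorphism over $\sN^\circ$ and on coarse moduli spaces.

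\emph{Step 2: the family.} Now let $T$ be an \'etale chart of $\sN_1$ with a balanced basis $\theta$, and put $\sM_T=\sM\times_{\sN_1}T$. The divisor of $\sum\theta_i$ defines a representable quasi-finite morphism $\sM_T\to T\times\sP$. Let $\sMbar_T$ be the normalization of $T\times\sP$ in $\sM_T$. It is proper over $T$, and its restriction to $T^\circ$ is $\sM_T$.

Since $\sMbar_T$ is finite over $T\times\sP$, a morphism $Q^\circ\to\sM_T$ extends to $\sMbar_T$ if and only if it extends to $T$ and the pair $(X,\dv\sum\theta_i)$ extends to a stable family. By Lemma~\ref{change of basis}, neither this condition nor the underlying polarized family depends on $\theta$. So the stacks $\sMbar_T$ and their polarized families glue. Condition a) says that the morphism extends to $\sN$, and we obtain the universal property. Along an arc, the family is the canonical model by definition.

\emph{Step 3: projectivity.} By Lemma~\ref{change of basis}, the balanced bases define a $\mathrm{PGL}_N$-torsor over $\sN_1$. The tuple $\Phi$ is a rational section of the associated projective bundle of $(r+1)$-tuples of forms of degree $\ell$. Let $\mathscr G$ be its normalized graph. It is projective over $\sN_1$, so its coarse moduli space is projective.

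Over a chart $T$, the stack $\mathscr G$ is the normalized blow-up of the fractional ideal generated by the entries of all the $\Phi_I$. The coarse moduli space of $\sMbar_T$ is the normalized graph of $T\dashrightarrow\cP$, which is the normalized blow-up of the entries of $\Phi(\sum\theta_i)$. By \eqref{order of Phi} the two ideals have the same order on arcs. So $\sMbar$ and $\mathscr G$ have the same coarse moduli space.
\end{proof}

\section{The Toroidal Structure}\label{4}
We allow singular fibers, as long as they are not seen by the periods.

\begin{definition}
A family $f:X\to S^\circ$ in $\sM$ over a smooth variety has \emph{regular periods} if $f_*\omega_{X/S^\circ}$, with the metric $\|\Omega\|^2=\int|\Omega|^2$, is the smallest nonzero piece of the Hodge filtration of a polarized integral variation of Hodge structures on $S^\circ$.
\end{definition}

Every smooth family has regular periods, and the property is preserved by pull-back. In Sects.~\ref{4.1}--\ref{4.3} we consider a one-parameter family of degenerations.

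\begin{assumption}\label{surface}
$S$ is a smooth affine surface with \'etale coordinates $t,u$. The curves $\Delta=\{t=0\}$ and $C=\{u=0\}$ are irreducible and meet in one point $o$. The family $f:X\to S^\circ=S\setminus\Delta$ has regular periods. We may replace $S$ by an \'etale neighborhood of $o$, and $t$ by a root of $t$. We call these the \emph{allowed changes}.
\end{assumption}

In this setting $t$ always denotes a reduced equation of $\Delta$. We write $X_C$ for the restriction of $X$ to $C\setminus\{o\}$. The obstruction to representing the polarization by a line bundle is a torsion Brauer class on $S^\circ$. It vanishes \'etale locally at $o$, since $\Delta$ is smooth. So we may assume that $L$ is a line bundle.

\subsection{Volumes and Minimal Models}\label{4.1}
We compute the volume of a fiber in two ways.

After an allowed change, the monodromy around $\Delta$ is unipotent. Let $\Omega$ generate the canonical extension of $f_*\omega_{X/S^\circ}$. We can take $\Omega$ algebraic: an algebraic generator over $S^\circ$ has moderate growth, so it differs from a generator of the extension by a power of $t$ and a unit. The nilpotent orbit theorem \cite{Sch} gives
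\begin{equation}\label{Hodge}
\|\Omega\|^2=P_u(\log|t|^{-1})+o(1)\qquad(t\to0),
\end{equation}
locally uniformly along $\Delta$. Here $P_u$ is a nonzero polynomial of bounded degree, whose coefficients are \emph{continuous in $u$}.

The second way is the formula of Boucksom--Jonsson \cite{BJ}. Let $W$ be a manifold, proper over a disk with coordinate $\tau$, whose central fiber $\sum b_iE_i$ has simple normal crossings. Let $\eta$ be a meromorphic top form whose poles are simple and lie in the central fiber. Let $e+1\geqslant1$ be the largest number of polar components with a common point. Then, as $\tau\to0$,
\begin{equation}\label{volume}
\int_{W_\tau}\Big|\frac{\eta}{d\log\tau}\Big|^2=(c_e+o(1))\,(\log|\tau|^{-1})^e\sum_Z\frac1{b_Z}\int_Z|\Res_Z\eta|^2 .
\end{equation}
Here $Z$ runs over the strata of codimension $e+1$ of the polar divisor, $b_Z$ is the product of the $b_i$ with $Z\subset E_i$, and $c_e>0$ is a universal constant with $c_0=1$.

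Consider the nowhere vanishing top form on $X$
\[
\omega:=\Omega\wedge\frac{dt}{t}\wedge du.
\]

\begin{lemma}\label{poles}
For $p\in\Delta$, the form $\omega/(u-u(p))$ has at most simple poles on every normal birational model of $X$ over $S$. The only divisor centered over $S^\circ$ along which $\omega/u$ has a pole is $X_C$. On a proper smooth model where $t=0$ has normal crossings, $\omega$ has a pole along a divisor which dominates $\Delta$.
\end{lemma}

\begin{proof}
The fibers of $f$ are canonical. By inversion of adjunction, $X$ is canonical and $(X,\{u=\text{const}\})$ is plt. This proves the statements over $S^\circ$. By \eqref{Hodge} and Fubini's theorem, $|t|^{2\epsilon}|u-u(p)|^{2\epsilon-2}|\omega|^2$ is integrable over a neighborhood of any point of $\Delta$, for every $\epsilon>0$. This excludes multiple poles. On the other hand, $|\omega|^2$ is not integrable over any such neighborhood, because $P_u\neq0$.
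\end{proof}

A \emph{dlt model} is a $\Q$-factorial dlt pair $(\cY,D)$, projective over $S$ and birational to $X$ over $S$, such that $D=\sum D_j$ is the reduced preimage of $\Delta$ and $\dv\omega=-D$. By Lemma~\ref{poles}, the pair $(\cY,D+\dv(u-u(p)))$ is log canonical for every $p\in\Delta$. So all strata of $D$ dominate $\Delta$. Moreover, $Y:=\dv(u)$ is the birational transform of $X_C$. It is normal, because $(\cY,Y)$ is plt.

A priori the special degeneration $(Y,D|_Y)$ is only log canonical, and its skeleton could be larger than that of its neighbors. The following proposition shows that this does not happen.

\begin{proposition}\label{equisingular}
Let $(\cY,D)$ be a dlt model, and let $U\subset\cY$ be the open set where $(\cY,D+Y)$ has simple normal crossings. Then every lc center of $(Y,D|_Y)$ meets $U$. In particular, $(Y,D|_Y)$ is dlt, and each $D_j\cap Y$ is reduced and is a disjoint union of irreducible components.
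\end{proposition}

\begin{proof}
\emph{Step 1: the expected strata.} Let $Z$ be a stratum of $D$, and write $Z_p$ for its fiber over $p\in\Delta$. A generic point $\xi$ of $Z_o=Z\cap Y$ is an lc center of $(\cY,D+Y)$. The $\Q$-Cartier divisors $Y$ and $D_j\supset Z$ pass through $\xi$, and their number equals its codimension. By \cite[Proposition 34]{dFKX}, near $\xi$ the pair is an abelian quotient of a simple normal crossing pair. So it is \'etale locally a simplicial toric variety with its boundary. Since $Y$ is Cartier, this toric variety is the product of the $u$-line and the toric variety that describes the generic point of $Z$. The latter is smooth. Hence $\xi\in U$.

\emph{Step 2: the general degeneration.} Let $e+1$ be the largest codimension of a stratum of $D$. From now on $Z$ denotes a stratum of this codimension. Put $\rho_Z=\Res_Z\omega$. Apply \eqref{volume} over the curve $u=u(p)$, for general $p$. We find that $P_{u(p)}$ has degree $e$ and leading coefficient
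\begin{equation}\label{leading}
c_e\sum_Z\frac1{b_Z}\int_{Z_p}\Big|\frac{\rho_Z}{du}\Big|^2.
\end{equation}
By continuity $\deg P_0\leqslant e$, and as $p\to o$ the number \eqref{leading} tends to the coefficient $\kappa$ of degree $e$ of $P_0$. In particular, each integral in \eqref{leading} stays bounded.

\emph{Step 3: the limit of the integrals.} The stratum $Z$ is a minimal lc center, so it is klt with its different. The different equals $-\dv\rho_Z$, which is integral, so it is zero. By adjunction $(Z,Z_o)$ is log canonical. Apply \eqref{volume} to a log resolution of $(Z,Z_o)$, with $\tau=u$ and $\eta=\rho_Z/u$. Since the integrals are bounded, the polar components of $\eta$ are pairwise disjoint. By the connectedness theorem \cite[Theorem 5.48]{KM}, the polar divisor has connected fibers over $Z$. It maps into $Z_o$, and it contains the strict transform of $Z_o$. Hence it has no exceptional component, and \eqref{volume} says that the integral over $Z_p$ tends to the integral over $Z_o$. Thus
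\begin{equation}\label{kappa}
\kappa=c_e\sum_Z\frac1{b_Z}\int_{Z_o}\Big|\frac{\rho_Z}{du}\Big|^2.
\end{equation}

\emph{Step 4: the special degeneration.} Let $(Y',D')$ be a dlt modification of $(Y,D|_Y)$ which is an isomorphism over $U\cap Y$. By Step 1, the components of the $Z_o$ give strata of $D'$ of codimension $e+1$. Apply \eqref{volume} over $C$, to a log resolution of $(Y',D')$ which creates no new poles. Since $\deg P_0\leqslant e$, there is no stratum of larger codimension. So $\kappa$ is a sum of positive terms, one for each stratum of $D'$ of codimension $e+1$. By \eqref{kappa}, the components of the $Z_o$ already account for all of $\kappa$. So there is no other stratum of this codimension.

All minimal lc centers of $(Y',D')$ have the same dimension, because $K_{Y'}+D'\sim0$ and the fiber is connected \cite[Theorem 4.40]{Kol13}. Hence every lc center contains a component of some $Z_o$, and so it meets $U$. Finally, if two components of $D_j\cap Y$ met, their intersection would contain an lc center. This is impossible, since $D_j\cap Y\cap U$ is smooth.
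\end{proof}

\begin{lemma}\label{good model}
After taking a sufficiently divisible root of $t$ and passing to an \'etale neighborhood of $o$, there is a dlt model such that $D=\dv(t)$, each $D_j\to\Delta$ has geometrically irreducible generic fiber, and $X\dashrightarrow\cY$ contracts no divisor.
\end{lemma}

\begin{proof}
By semistable reduction at the generic point of $\Delta$, there is a smooth $W$, projective over $S$, which resolves $X$ over $S^\circ$, and on which $\dv(t)$ has simple normal crossing support $D_W$ and is reduced over the generic point of $\Delta$. Put $F=\dv\omega+D_W\sim K_W+D_W$. By Lemma~\ref{poles}, $F$ is effective, contains all divisors over points of $\Delta$, and misses a divisor which dominates $\Delta$. It also misses all divisors of $X$. So the direct image of $\cO(mF)$ is $\cO_S$ for all $m\geqslant0$.

The klt pair $(W,D_W-\epsilon\dv(t))$ has a good minimal model over $S^\circ$, namely a terminalization of $X$. By \cite[Theorem 1.1]{HX} it has one over $S$, which is reached by a $(K_W+D_W)$-MMP. This MMP contracts only components of $F$. At the end $F$ is semiample, hence zero. We get a dlt model with $D=\dv(t)$. Since the fiber $D_j\cap Y$ is reduced, the Stein factorization of $D_j\to\Delta$ is \'etale over $o$. Pass to an \'etale neighborhood of $o$ which splits these covers, and take a small $\Q$-factorialization.
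\end{proof}

\subsection{Lifting Sections}\label{4.2}
Fix a model as in Lemma~\ref{good model}. The fiber $D_j\cap Y$ is connected, so by Proposition~\ref{equisingular} it is irreducible. Since $(Y,D|_Y)$ is dlt, the divisors $D_j\cap Y$ are the only lc places along which $t$ vanishes to order one. Hence every component of a stable model defined over $C$ is one of them.

Pull $L$ back to the resolution of $X$, and take the closure and the birational transform. This gives a Weil divisor $L_\cY$ whose multiples have the same sections over $S^\circ$ as those of $L$. It is Cartier at the generic point of $D_j\cap Y$. We use it to define the order $w_j(g)$ along $D_j$ of a section $g\in H^0(X,mL)$, and the order $w_j^0(g_0)$ along $D_j\cap Y$ of a section $g_0\in H^0(X_C,mL)$. We always have
\begin{equation}\label{semicontinuity}
w_j(g)\leqslant w_j^0(g|_C).
\end{equation}
Call $g$ \emph{transversal} if $g|_C\neq0$ and equality holds for all $j$.

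\begin{proposition}\label{lifting}
\leavevmode
\begin{itemize}
\item[a)] Every nonzero $g_0\in H^0(X_C,mL)$, $m\geqslant1$, has a transversal lift.
\item[b)] Let $s\in H^0(X,L)$ be transversal, and suppose that the stable model of $s|_C$ is defined over $C$. Then $(X,\dv s)$ extends to a stable family over a neighborhood of $o$.
\end{itemize}
\end{proposition}

\begin{proof}
For integers $a_j$, the divisor $M=mL_\cY-\sum a_jD_j$ is big over $S$. The variety $\cY$ is klt with $K_\cY\sim0$. By \cite{BCHM}, an $M$-MMP followed by a birational morphism leads to the ample model $(\cX,M_\cX)$. Over $S^\circ$ it is $(X,mL)$. As for $\cY$, the divisor $\cX_C=\dv(u)$ is normal.

We claim that the components of the fiber $\cX_o$ are birational images of some of the $D_j\cap Y$, and that $\cY\dashrightarrow\cX$ is an isomorphism at their generic points.

Let $\cX'$ be any variety which occurs in the process, including the bases of the flips. On it $\dv\omega=-\dv(t)$, so a $\Q$-factorial dlt modification of $(\cX',\dv(t))$ is a dlt model. By Proposition~\ref{equisingular} for that model, every component $E'$ of $\dv(t)$ on $\cX'$ has an irreducible fiber $E'_o$, of dimension $n$. Now let $\rho:\cX''\to\cX'$ be one of the birational morphisms in the process, and $E''$ the strict transform of $E'$. Then $E''_o\to E'_o$ is a surjection of irreducible $n$-folds. A general point of $E''_o$ lies on no other component of $\cX''_o$, so it is isolated in its fiber under $\rho$. By Zariski's main theorem, $\rho$ is an isomorphism there. Going backwards through the process proves the claim.

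a) Take $a_j=w_j^0(g_0)$. The sheaf $\cO(M_\cX)$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM}, so its restriction to $\cX_C$ is reflexive. By the claim, $g_0$ is a section of this restriction. By Kawamata--Viehweg vanishing, $H^1(\cX,\cO(M_\cX))=0$. As $\cX_C$ is principal, $g_0$ lifts to $H^0(\cX,M_\cX)=H^0(\cY,M)$. The lift is transversal by \eqref{semicontinuity}.

b) Take $m=1$ and $a_j=w_j(s)$, and let $\Theta$ be the divisor of $s$ as a section of $M_\cX$. For $k\geqslant1$, the same vanishing shows that $H^0(\cX_C,kM_\cX)$ is the image of $H^0(\cY,kM)$. By a) and \eqref{semicontinuity}, it consists of the $g_0$ with $w_j^0(g_0)\geqslant kw_j^0(s|_C)$ for all $j$. The valuations of the $D_j\cap Y$ lie in the skeleton, and include the components of the stable model of $s|_C$. By Lemma~\ref{sections}, $(\cX_C,\Theta|_{\cX_C})$ is that stable model. By inversion of adjunction, $(\cX,\epsilon\Theta+\dv(tu))$ is log canonical near $\cX_o$. So $(\cX,\Theta)$ is a stable family near $o$ \cite[Theorem 4.54]{Kol23}.
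\end{proof}

\begin{lemma}\label{transversal bases}
\leavevmode
\begin{itemize}
\item[a)] Let $\theta_1,\ldots,\theta_N\in H^0(X,L)$ be transversal sections which restrict to a theta basis on $C$. After shrinking $S$, they form a basis of $f_*L$ over $S^\circ$. The section $\sum z_it^{c_i}\theta_i$ is transversal for all $c_i\in\Z$ and $z_i\in\cO(S)^*$.
\item[b)] If a basis of $f_*L$ over $S^\circ$ is a theta basis on $S$, then its members are transversal.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $j$, and put $e_i=t^{-w_j(\theta_i)}\theta_i$ and $\Lambda_j=\{g\in H^0(X,L);\ w_j(g)\geqslant0\}$.

a) By \eqref{independence}, the restrictions of the $e_i$ to $D_j\cap Y$ are linearly independent over $\C$. So their restrictions to $D_j$ are linearly independent over $\C(\Delta)$, and the $e_i$ form a basis of $\Lambda_j$ at the generic point of $\Delta$. Thus $\Lambda_j$ is a coherent reflexive extension of $f_*L$. It is locally free of rank $N$, since $S$ is a smooth surface. The $e_i$ are linearly independent in $\Lambda_j/(t,u)\Lambda_j$, so they form a basis near $o$. For $s=\sum z_it^{c_i}\theta_i$ we have
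\[
w_j(s)\geqslant\min_i\big(c_i+w_j(\theta_i)\big)=\min_i\big(c_i+w_j^0(\theta_i|_C)\big)=w_j^0(s|_C).
\]

b) Apply \eqref{independence} along the arc $u=u(p)$ for general $p$. It shows that the restrictions of the $e_i$ to $D_j$ are linearly independent over $\C(\Delta)$. Since $\theta$ is a basis over $S^\circ$, we get $\Lambda_j=\bigoplus\cO(S)e_i$. By Proposition~\ref{lifting} a), the $e_i|_C$ generate the rank $N$ module $\{w_j^0\geqslant0\}$. So none of them is divisible by $t$ in this module, that is, $w_j^0(e_i|_C)=0$.
\end{proof}

\subsection{Extension across a Smooth Boundary}\label{4.3}
\begin{proposition}\label{smooth boundary}
Under Assumption~\ref{surface}, the following statements hold after allowed changes.
\begin{itemize}
\item[a)] If $\theta$ is a theta basis on $S$, $c_i\in\Z$ and $z_i\in\cO(S)^*$, then $(X,\dv\sum z_it^{c_i}\theta_i)$ extends to a stable family over $S$.
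\item[b)] The morphism $S^\circ\to\sM$ extends to $S\to\sMbar$.
\end{itemize}
\end{proposition}

\begin{proof}
a) Make an allowed change so that the stable model of the restriction to $C$ is defined over $C$. Then choose $\cY$ by Lemma~\ref{good model}, and apply Lemma~\ref{transversal bases} and Proposition~\ref{lifting} b).

b) We first extend the family of branchvarieties. Choose a theta basis $\theta^0$ along $C$, and let $\Pi$ be its polyhedron from Sect.~\ref{2.3}. Over the simplex $\{I\geqslant0,\ |I|=\ell\}$ it is cut out by finitely many inequalities
\[
k+\langle I,c\rangle\geqslant F(c),\qquad c\in\Sigma\subset\Q^N,
\]
where $F(c)$ is the minimum of the left side on $\Pi$. After an allowed change, every $c\in\Sigma$ is integral and the stable model of $\sum t^{c_i}\theta^0_i$ is defined over $C$. The toric variety of $\Pi$, regarded over the $t$-line, then has reduced fibers. Let $\cB_S$ be its pull-back to $S$.

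Choose $\cY$, and transversal lifts $\theta_i$ of the $\theta_i^0$. By Lemma~\ref{transversal bases} a), they identify $|L|$ with $\cB_S$ over $S^\circ$. After shrinking $S$, the moduli map $|L|\to\cP$ is given by $\Phi=\sum\Phi_Iz^I$ with entries in $\cO(S^\circ)[z]$.

Let $c\in\Sigma$ and $z\in\T$. The section $s=\sum z_it^{c_i}\theta_i$ is transversal, so by Proposition~\ref{lifting} b) its moduli map is regular at $o$. Hence the entries of $\Phi(s)$ generate a principal fractional ideal near $o$. It is trivial on $S^\circ$, so it is generated by a power of $t$. Restricting to $C$ and using \eqref{order of Phi}, we see that the exponent is $F(c)$. As this holds for every $z$,
\[
\ord_\Delta\Phi_I+\langle I,c\rangle\geqslant F(c)\qquad\text{for all } I \text{ and all } c\in\Sigma.
\]
So the entries of $\Phi$ are sections of $\cO(1)$ on $\cB_S$. By Proposition~\ref{torus} they have no common zero over $o$, and hence none over a neighborhood of $o$. Thus $\cB_S\to\cP\times S$ is a family of branchvarieties, and we get a morphism $S\to\sN$.

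By Proposition~\ref{local theta} there is now a theta basis on $S$, \'etale locally. Each $g_{ij}$ is a power of $t$ times a unit, so after an allowed change there is a balanced basis on $S$. By a), its sum extends to a stable family. Both conditions of Theorem~\ref{compactification} hold.
\end{proof}

\subsection{Normal Crossing Boundaries}\label{4.4}
Now let $S$ be any smooth variety, $\Delta$ a simple normal crossing divisor, and $S^\circ=S\setminus\Delta$. A \emph{toroidal modification} is locally the normalized blow-up of an ideal generated by monomials in the equations of the branches of $\Delta$. It is given by a subdivision of the cone complex of $(S,\Delta)$.

\begin{lemma}\label{monomial}
Let $\phi:S^\circ\to\PP^k$ be a morphism. Suppose that for every surface $(S_1,\Delta_1,o)$ as in Assumption~\ref{surface}, and every morphism $S_1\to S$ sending $S_1^\circ$ into $S^\circ$, the composition $S_1\dashrightarrow\PP^k$ is regular at $o$. Then the normalized graph of $\phi$ is a toroidal modification of $S$.
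\end{lemma}

\begin{proof}
Let $\mathcal I$ be the base ideal of $\phi$. It is trivial on $S^\circ$. Fix $p\in\Delta$ and \'etale coordinates $x_1,\ldots,x_a,y_1,\ldots,y_b$ at $p$, with $\Delta=\{x_1\cdots x_a=0\}$. Expand generators of $\mathcal I$ as power series in $x$, with coefficients regular on the stratum $x=0$. Let $\mathcal J\supset\mathcal I$ be generated by the monomials which occur. It suffices to show that $\mathcal I$ and $\mathcal J$ have the same order on every arc $\gamma$ centered at $p$.

For general constants $\alpha_i,\beta_j$, the formulas
\[
x_i=(1+\alpha_iu)\,\gamma^*x_i,\qquad y_j=\gamma^*y_j+\beta_ju
\]
define, \'etale locally, a family of arcs $\gamma_u$ with $\gamma_0=\gamma$. This is a morphism $S_1\to S$ as in the statement. The center of $\gamma_u$ and the leading coefficients of the $\gamma_u^*x_i$ move along a general line through their initial value. So for general $u$ there is no cancellation among the lowest terms of a generator, and
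\[
\ord_{\gamma_u}\mathcal I=\ord_{\gamma_u}\mathcal J=\ord_\gamma\mathcal J.
\]
By hypothesis, $\mathcal I\cO_{S_1}$ is principal near $o$. It is trivial on $S_1^\circ$, so it is generated by a power of $t$. Hence $\ord_{\gamma_u}\mathcal I$ is constant near $u=0$.
\end{proof}

\begin{theorem}\label{toroidal}
Let $S^\circ\to\sM$ be a family with regular periods, for example a smooth family.
\begin{itemize}
\item[a)] The normalized graph $S'$ of $S\dashrightarrow\cMbar$ is a toroidal modification of $(S,\Delta)$.
\item[b)] \'Etale locally on $S'$ there is a Kummer cover, branched along the boundary, which maps to $\sMbar$. It carries a balanced basis and the family of canonical models.
\item[c)] Suppose that $\theta$ is a theta basis on $S$. Then the normalized graph of the map
\[
S\times\PP^{N-1}\dashrightarrow\cP,\qquad(p,z)\longmapsto\Big(X_p,\dv\sum z_i\theta_i\Big),
\]
is a toroidal modification, for the boundary consisting of $\Delta$ and the coordinate hyperplanes.
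\end{itemize}
\end{theorem}

\begin{proof}
A rational map from a normal variety to a projective variety is regular if it becomes regular on an \'etale or finite cover. So a) follows from Lemma~\ref{monomial} and Proposition~\ref{smooth boundary} b). In the same way c) follows from Proposition~\ref{smooth boundary} a), because on a test surface the coordinates $z_i$ become units times powers of $t$.

For b), let $\mathscr S$ be the normalization of $S'\times_{\cMbar}\sMbar$ in $S^\circ$. It is a normal Deligne--Mumford stack with coarse moduli space $S'$, and it equals $S^\circ$ over $S^\circ$. \'Etale locally on $S'$, it has a chart which is a finite cover of $S'$, \'etale over $S^\circ$. Since $S'$ is toroidal, this is a Kummer cover by Abhyankar's lemma. The rest follows from Theorem~\ref{compactification}.
\end{proof}

By b), the hypothesis of c) holds \'etale locally after a toroidal modification and a Kummer cover.

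\section{Abelian Varieties and K3 Surfaces}\label{5}
\begin{proposition}\label{abelian}
For a degeneration of polarized abelian varieties, the canonical model is the model given by Olsson's compactification.
\end{proposition}

\begin{proof}
We may complete $R$ and make a base change. We use the following facts from \cite[\S4.2]{Zhu}. A finite Heisenberg group $G$ acts on $(X,L)$, and $V$ is an absolutely irreducible representation of $G$. The action extends to Olsson's polarized model, and that model is the stable model of a section $\vartheta$.

So the lattice $\Lambda(\vartheta)$ is $G$-invariant, by Lemma~\ref{sections}. Let $\Lambda$ be the lattice spanned by a balanced basis $\theta$. By Theorem~\ref{canonical model}, each element of $G$ maps $\Lambda$ to a multiple of itself. Having finite order, it preserves $\Lambda$. Since the residue field has characteristic zero, the reduction of $\Lambda$ is an irreducible representation of $G$. By Nakayama's lemma all $G$-invariant lattices are proportional, so we may assume that $\Lambda=\Lambda(\vartheta)$. Then for every $v\in\Sk$,
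\[
v(\vartheta)=\min_{g\in\Lambda}v(g)=v\Big(\sum_i\theta_i\Big).
\]
We conclude by Lemma~\ref{sections}.
\end{proof}

\begin{remark}
If $N=1$, then $\sMbar$ is the normalization of the closure of $\sM$ in $\sP$. For principally polarized abelian varieties we recover the stable pair compactification of \cite{Ale}, up to normalization. For other polarizations the limits are Olsson's, but condition a) of Theorem~\ref{compactification} may subdivide his fan further.
\end{remark}

\begin{corollary}\label{K3}
Let $\sM$ be the moduli stack of primitively polarized K3 surfaces of degree $2d$ with rational double points, and $\mathcal F_{2d}=\Gamma\backslash\mathbb D$ its coarse moduli space. Then $\cMbar$ is a semitoroidal compactification of $\mathcal F_{2d}$.
\end{corollary}

\begin{proof}
By \cite[Theorem 7.18]{AE}, a normal compactification of $\mathcal F_{2d}$ is semitoroidal if it is dominated by a toroidal compactification and dominates the Baily--Borel compactification.

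For a sufficiently small neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, the smooth variety $S^\circ=\Gamma'\backslash\mathbb D$ carries a family in $\sM$ with regular periods. Let $S$ be a smooth toroidal compactification with simple normal crossing boundary, for a $\Gamma$-admissible collection of fans. By Theorem~\ref{toroidal}, the normalized graph $S'$ of $S\dashrightarrow\cMbar$ is given by a subdivision of these fans. The subdivision is $\Gamma$-invariant, because the graph is. So $S'/(\Gamma/\Gamma')$ is a toroidal compactification of $\mathcal F_{2d}$ which dominates $\cMbar$.

For divisible $m$, the $m$-th power of the relative canonical sheaf of the universal family descends to a line bundle $\lambda_m$ on $\sMbar$. Along an arc, the norm of a generator of $\lambda_m$ grows like a power of $\log|t|^{-1}$, by \eqref{volume}. So $\lambda_m$ restricts to the canonical extension of the $m$-th power of the Hodge bundle on every arc. The same is true of the ample Hodge bundle on the Baily--Borel compactification. Hence, for large divisible $m$, the modular forms of weight $m$ extend to sections of $\lambda_m$ with no common zero. They define the required morphism from $\cMbar$ to the Baily--Borel compactification.
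\end{proof}

\end{document}
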